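\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Universal structure of eigenfunctions]{Universal structure of eigenfunctions for typical quasi-periodic Jacobi operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_x$ be a Jacobi operator on $l^2(\Z)$ with analytic coefficients and one irrational frequency $\omega$. Jitomirskaya and Liu found the exact exponential asymptotics of the eigenfunctions and transfer matrices of the almost Mathieu operator in the regime $L(E)>\beta(\omega)$. They conjectured that the same formulas hold for general analytic potentials and almost every phase, and also around most local maxima of an eigenfunction. We prove this for every $\omega$ and almost every analytic potential, with no condition on the coupling, the symmetry or the acceleration. Some potentials do have to be excluded. The exceptional phases have Hausdorff dimension zero, and at large scales no local maximum is exceptional. The proof carries the combination of subharmonic large deviation estimates and the avalanche principle, as in Goldstein--Schlag \cite{GS}, Bourgain--Jitomirskaya \cite{BJ} and Tao \cite{T}, to arbitrary frequencies.
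\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be irrational, and let $a,b$ be real analytic functions on $\T=\R/\Z$ such that $b$ has no zeros. We study the real solutions of
\begin{equation}\label{eq}
(H_x\phi)(n)=-b(x+(n+1)\omega)\phi(n+1)-b(x+n\omega)\phi(n-1)+a(x+n\omega)\phi(n)=E\phi(n).
\end{equation}
The Schr\"odinger case is $b=1$. Put
\[
\Phi(n)=\begin{pmatrix}\phi(n)\\ b(x+n\omega)\phi(n-1)\end{pmatrix},\qquad
A(x,E)=\frac1{b(x+\omega)}\begin{pmatrix}a(x)-E&-1\\ b(x+\omega)^2&0\end{pmatrix}\in SL_2(\R).
\]
For an integer interval $I=[s,s')$ the matrix
\[
M_I(x,E)=A(x+(s'-1)\omega,E)\cdots A(x+s\omega,E)
\]
sends $\Phi(s)$ to $\Phi(s')$. For $n\ge0$ write $M_n=M_{[0,n)}$ and $M_{-n}=M_{[-n,0)}^{-1}$. Let $H_I(x)$ be the Dirichlet restriction of $H_x$ to $I$. Its eigenvalues are simple. With $q_k$ the continued fraction denominators of $\omega$, set
\[
L=L(E)=\lim_{n\to\infty}\frac1n\int_\T\log\|M_n(x,E)\|\,dx,\qquad
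\beta=\beta(\omega)=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}.
\]

\begin{remark}\label{facts}
\begin{enumerate}
\item For $P,Q\in SL_2(\R)$ and $v\in\R^2$ put
\[
\alpha_0=\|QP\||v|,\qquad \alpha_-=\|Q\||P^{-1}v|,\qquad \alpha_+=\|P\||Qv|.
\]
Then
\begin{equation}\label{three}
\alpha_0\le\alpha_-+\alpha_+,\qquad \alpha_\mp\le\alpha_0+2\alpha_\pm .
\end{equation}
Indeed, let $|v|=1$ and write $QP=(Qv)(P^Tv)^T+(Qv^\perp)(P^Tv^\perp)^T$. The first term has norm at most $\alpha_+$. Since $|P^Tv^\perp|=|P^{-1}v|\le\|P\|$, the norm of the second lies between $\alpha_--\alpha_+$ and $\alpha_-$. This gives the bounds for $\alpha_0$ and $\alpha_-$. For $\alpha_+$ replace $(P,Q)$ by $(Q^{-1},P^{-1})$.

\item Since $A^{-1}\partial_EA=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, every solution satisfies
\begin{equation}\label{green}
\det\big(\Phi(s'),(\partial_EM_{[s,s')})\Phi(s)\big)=\sum_{s\le n<s'}\phi(n)^2 .
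\end{equation}

\item If $q<q'$ are consecutive denominators, then $\frac1{2q'}<\|q\omega\|<\frac1{q'}$. Any $q'$ consecutive points of an orbit $y+j\omega$ are $\frac1{2q'}$-separated.
\end{enumerate}
\end{remark}

Given $n\ge1$, take the consecutive denominators with $q<2n\le q'$, and let $j=\lfloor n/q\rfloor$. Set
\[
R_i=e^{-Liq}\frac{(q')^i}{i!}\quad(i\ge0),\qquad G_0=1,\qquad G_i=\frac{e^{Lq}}{R_{i-1}}\quad(i\ge1),
\]
and define
\begin{align*}
f(n)&=R_je^{-L(n-jq)}+R_{j+1}e^{-L((j+1)q-n)},\\
g(n)&=G_je^{-L(n-jq)}+G_{j+1}e^{-L((j+1)q-n)}.
\end{align*}
For $L>\beta$ these are, up to factors $e^{o(n)}$, the functions of Jitomirskaya and Liu \cite{JL}. They proved that $f$ and $g$ describe the eigenfunctions and the transfer matrices of the almost Mathieu operator, and that $f$ reappears around each nonresonant local maximum of an eigenfunction. In \cite[Section 1]{JL} they conjectured the same for general analytic potentials, for almost every phase and most local maxima.

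To say what a typical potential is, fix any $\rho,\xi>0$. Let $\PP$ be the uniform product measure on $\Omega=[-1,1]^{\Z\setminus\{0\}}$, and put
\[
a_t(x)=a(x)+\rho\sum_{k\ge1}e^{-\xi k}\big(t_k\cos2\pi kx+t_{-k}\sin2\pi kx\big),\qquad t\in\Omega .
\]
Families of this kind are used in Avila's global theory \cite{A}. The function $a$ is arbitrary, and $a_t-a$ can be made as small as we like on any given strip.

We call a nonzero solution \emph{$\Gamma$-tame on $[-S,S]$} if
\[
|\Phi(k)|\le\Gamma(1+|k|)|\Phi(0)|\qquad\text{for }|k|\le S .
\]
Our result is the following.

\begin{theorem}\label{main}
Fix $\omega,a,b,\rho,\xi$. For $\PP$-almost every $t$, the operators with coefficients $a_t,b$ admit a set $\cE\subset\R$ of Hausdorff dimension zero with the following properties.
\begin{enumerate}
\item[{\rm(1)}] The phases $x$ for which \eqref{eq} has a nonzero polynomially bounded solution with some $E\in\cE$ form a set of Hausdorff dimension zero.

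\item[{\rm(2)}] Let $E\notin\cE$ be a point of the spectrum with $L(E)>\beta$. There is $C_*=C_*(E)$, and for any $\Gamma\ge1$ and $\eta>0$ there is $n_0$, such that the following holds for all $n\ge n_0$ and all $x$. If a solution is $\Gamma$-tame on $[-S,S]$, where $S\ge2n$ and $S\ge\min(C_*n,q'/\Gamma)$, then
\begin{equation}\label{asym}
e^{-\eta n}f(n)\le\frac{|\Phi(\pm n)|}{|\Phi(0)|}\le e^{\eta n}f(n),\qquad
e^{-\eta n}g(n)\le\|M_{\pm n}(x,E)\|\le e^{\eta n}g(n).
\end{equation}

\item[{\rm(3)}] Let $E$ be as in {\rm(2)}, let $\phi$ be an eigenfunction, and let $|\Phi|$ attain its maximum at $m_0$. For any $\eps>0$ there are $\delta>0$ and $k_*$ with the following property. Let $k_1>\dots>k_p\ge k_*$, and let $j_1,\dots,j_p$ be nonzero integers with $2|j_i|q_{k_i}e^{\eps q_{k_i}}<q_{k_i+1}$. Then at the site $m=m_0+\sum_ij_iq_{k_i}$ one has
\[
\left|\log\frac{|\Phi(m+s)|}{|\Phi(m)|}-\log\frac{|\Phi(m_0+s)|}{|\Phi(m_0)|}\right|\le e^{-\delta q_{k_p}}\qquad\text{for }|s|\le\delta q_{k_p}.
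\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item A generalized eigenfunction, that is, a nonzero solution with $|\phi(k)|\le C(1+|k|)$, is tame on all of $\Z$. So for $x$ outside a set of dimension zero, \eqref{asym} holds for every generalized eigenfunction with $L(E)>\beta$. Part (2) is uniform in $x$, so it may be centered at any site $m$ with $|\Phi(m+k)|\le|\Phi(m)|$ for $|k|\le S$. Thus it applies at all such local maxima, with no nonresonance condition. Part (3) exhibits the hierarchy of peaks, each a copy of the main one. Since $f(n)\le e^{-(L-\beta-o(1))n}$, localization on $\{L>\beta\}$ follows as a by-product, by Schnol's theorem.

\item The conjecture cannot hold for every analytic potential. Take $\omega$ such that $0<\beta<\infty$ and the upper limit defining $\beta$ is attained along even $q_k$. Then $\beta(2\omega)\ge2\beta$. The choice $b=1$, $a=2\lambda\cos4\pi x$ gives the almost Mathieu operator with frequency $2\omega$. If $\beta<\log\lambda<2\beta$, then $L>\beta$ on the spectrum, yet there are no eigenvalues \cite{AYZ}. We do not determine the set of exceptional potentials, and we claim nothing at $L=\beta$.

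\item The spectral transition at $L=\beta$ is due to Avila--You--Zhou \cite{AYZ} and Jitomirskaya--Liu \cite{JL} for the almost Mathieu operator. It was extended to energies of acceleration one by Ge--Jitomirskaya \cite{GJ} and, for even potentials, by Han \cite{H}. For general analytic potentials, localization was proved for almost every frequency by Bourgain--Goldstein \cite{BG}, and for every Diophantine frequency at large coupling by Cao--Shi--Zhang \cite{CSZ}. To our knowledge, for $\beta>0$ the asymptotics \eqref{asym} have not been proved for a bounded analytic potential other than the cosine.

\item The proof of Theorem \ref{ldt} follows \cite{GS,BJ,T}: a subharmonic function is averaged along the orbit, and almost invariance is then used. See \cite{HZ} for Liouville versions. Counting resonances by zeros and discarding small slopes by a Sard argument are ideas from Goldstein--Schlag \cite{GS1,GS2} and Han--Schlag--Yang \cite{HSY}. Resonances were removed by varying a nonanalytic potential in \cite{Cha,Chu}. Lagrange interpolation enters localization proofs, in another role, in \cite{J}.
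\end{enumerate}
\end{remark}

\section{Large Deviation Theorem}

From now on $a$ is replaced by $a_t$. The parameters $(t,E)$ range over the compact set $\Omega\times[-E_*,E_*]$, where $E_*=1+\sup_{t,x}\|H_x\|$. Constants may depend on $\omega,a,b,\rho,\xi$. All estimates of this section are uniform in $(t,E)$ and in the phase.

Write $e(y)=e^{2\pi iy}$. Fix $C_0\ge3$ bounding the norms of $A$ and of its derivatives of order at most two in $(x,E)$, for $x$ in a fixed complex strip. Then $0\le L\le\log C_0$, and
\begin{equation}\label{lip}
\|M_m(y,E)-M_m(y',E')\|\le|m|C_0^{|m|}\big(|y-y'|+|E-E'|\big).
\end{equation}
We quote three results.
\begin{enumerate}
\item[(A)] For irrational $\omega$ the Lyapunov exponent depends continuously on the analytic cocycle \cite{AJS}; see also \cite{BJ}. So $L$ is continuous in $(t,E)$.

\item[(B)] Let $u\le C$ be subharmonic on a fixed annulus around the unit circle, with $\max_{|z|=1}u\ge-1$. On a smaller annulus, contained in $\{\frac12\le|z|\le2\}$, one has $u(z)=\int\log|z-\zeta|\,d\mu(\zeta)+u_0(z)$, where $\mu$ is the Riesz measure and $u_0$ is harmonic. The mass of $\mu$ and the $C^1$ norm of $u_0$ on the unit circle are bounded in terms of $C$ and the annulus \cite[Lemma 2.2]{GS1}.

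\item[(C)] A set defined by a bounded number of real polynomial equations and inequalities of degree at most $d$, where $d\ge2$, in a bounded number of variables has at most $d^C$ connected components \cite[Chapter 7]{BPR}.
\end{enumerate}

\begin{lemma}\label{upper}
For any $\sigma>0$ there is $C_\sigma$ such that $M_m(y,E)$ and its derivatives of order at most two in $(y,E)$ have norm at most $C_\sigma e^{(L+\sigma)m}$, for all $y\in\T$ and $m\ge0$.
\end{lemma}

\begin{proof}
At a given parameter choose $\ell$ with $\int\log\|M_\ell\|<\ell(L+\sigma/2)$. By submultiplicativity,
\[
\log\|M_m(y)\|\le\frac1\ell\sum_{0\le j<m}\log\|M_\ell(y+j\omega)\|+C\ell .
\]
By unique ergodicity and (A), the right side is at most $(L+\sigma/2)m$ for large $m$, uniformly in $y$ and in nearby parameters. Compactness gives the bound for $M_m$, with $\sigma/2$ in place of $\sigma$. The product rule then gives it for the derivatives.
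\end{proof}

Let $q<N\le q'$, where $q,q'$ are consecutive denominators. For $0<\eps<1$ we call $N$ \emph{$\eps$-regular} if
\[
q'\le Ne^{\eps q}.
\]
This condition becomes stronger as $\eps$ decreases. Every denominator greater than one is $\eps$-regular for every $\eps$.

\begin{lemma}\label{sines}
Let $N$ be $\eps$-regular and large depending on $\eps$. Let $J$ be a nonempty interval of at most $N$ integers, let $\frac12\le|\zeta|\le2$, and put $d_j=|e(y+j\omega)-\zeta|$. Then
\[
-3\eps N+\log\min_{j\in J}d_j\le\sum_{j\in J}\log d_j-|J|\log^+|\zeta|\le\eps N .
\]
\end{lemma}

\begin{proof}
Let $\tau=\eps/4$. For $r\le\tau$ the set $\{y:|e(y)-\zeta|<r\}$ is an arc of length at most $r/2$. So the mean in $y$ of $\log\max(|e(y)-\zeta|,\tau)$ lies between $\log^+|\zeta|$ and $\log^+|\zeta|+\tau$. By unique ergodicity, uniformly in $y,\zeta,J$,
\[
-o(N)\le\sum_{j\in J}\log\max(d_j,\tau)-|J|\log^+|\zeta|\le\tau N+o(N).
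\]
The upper bound follows.

Put $\nu(r)=\#\{j\in J:d_j<r\}$. The truncation at $\tau$ has increased the sum by $\int_0^\tau\nu(r)\,dr/r$. The part $\min(\nu,1)$ of $\nu$ contributes at most $\log(3/\min d_j)$. By Remark \ref{facts}(3), applied to $J$ and to its subintervals of length $q$,
\[
\nu(r)\le1+rq',\qquad \nu(r)\le\frac{2N}q(1+rq).
\]
Use the first bound for $r<r_0:=N/(qq')$ and the second for $r\ge r_0$. Since $0\le\log(1/r_0)\le\log q+\eps q$, and $q\to\infty$ with $N$,
\[
\int_0^\tau(\nu(r)-1)_+\frac{dr}r\le\frac Nq+\frac{2N}q(\log q+\eps q)+2N\tau=\Big(\frac52\eps+o(1)\Big)N .
\]
This gives the lower bound.
\end{proof}

\begin{theorem}\label{ldt}
For $0<\sigma<1$ there are $c,C>0$ with the following property. For any $\delta>0$ there is $\eps>0$ such that, for all large $\eps$-regular $N$ and all $\delta N\le m\le2N$, the set
\[
\{y:\log\|M_m(y,E)\|<(L-\sigma)m\}
\]
lies in a union of at most $Cm$ arcs of total length at most $e^{-cm}$.
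\end{theorem}

\begin{proof}
We first bound the measure. Set
\begin{equation}\label{k}
k=\Big\lfloor\frac{\sigma m}{4\log C_0}\Big\rfloor,\qquad u(e(y))=\frac1{m+k}\log\|M_{m+k}(y,E)\| .
\end{equation}
For $0\le j<k$ the product $M_{m+k}(y-j\omega)$ contains $M_m(y)$ as a factor. Hence
\begin{equation}\label{inv}
(m+k)\,u(e(y-j\omega))\le\log\|M_m(y)\|+\sigma m/4 .
\end{equation}
The function $u$ extends subharmonically to a fixed annulus. It is at most $\log C_0$ there, and its mean on the unit circle is at least $L$. Apply (B), and let $C_1$ bound the mass of $\mu$. Put
\[
w(y)=\int\log\frac3{\min_{0\le j<k}|e(y-j\omega)-\zeta|}\,d\mu(\zeta).
\]
Lemma \ref{sines} for the logarithmic potential, and unique ergodicity for $u_0$, give
\[
\frac1k\sum_{0\le j<k}u(e(y-j\omega))\ge L-o(1)-\frac{3C_1\eps N}k-\frac{w(y)}k\ge L-\frac\sigma4-\frac{w(y)}k,
\]
provided $\eps$ is small in terms of $\sigma$ and $\delta$.

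The integrand in $w$ is nonnegative, and $\int_\T|e(y)-\zeta|^{-1/2}dy\le C$. So Jensen's inequality gives $\int_\T e^{w/(2C_1)}dy\le Ck$. Thus $w\le\sigma k/4$ outside a set of measure at most $Cke^{-\sigma k/(8C_1)}\le e^{-cm}$. Outside this set, averaging \eqref{inv} and using $k\le m/4$, we get
\[
\log\|M_m(y)\|\ge(m+k)(L-\sigma/2)-\sigma m/4\ge(L-\sigma)m .
\]

Now let $\Theta(y)$ be the sum of the squares of the entries of $M_m(y)$, minus $e^{(2L-\sigma)m}$. For large $m$ the set $\{y\in\T:\Theta(y)<0\}$ contains the set in the statement. Its measure is exponentially small by the above, applied with $\sigma/2$. The function $\Theta$ is holomorphic and bounded by $3C_0^{2m}$ in the strip, and $\max_\T\Theta\ge e^{2Lm}(1-e^{-\sigma m})\ge\frac12$. By (B), applied to $m^{-1}\log|\Theta|$, it has at most $Cm$ zeros on $\T$. So $\{\Theta<0\}$ consists of at most $Cm$ arcs.
\end{proof}

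It is essential that the number $K$ in the next statement does not depend on $\delta$.

\begin{corollary}\label{count}
For $0<\sigma<1$ there is $K=K(\sigma)$ with the following property. For any $\delta>0$ there is $\eps>0$ such that, for all large $\eps$-regular $N$ and all $\delta N\le m\le N$, the set
\[
\{n\in[0,N):\log\|M_m(y+n\omega,E)\|<(L-\sigma)m\}
\]
can be covered by $K$ intervals of $m$ consecutive integers.
\end{corollary}

\begin{proof}
Take $k$ from \eqref{k} and put $m'=m+k$. Let $n$ be in the set. By \eqref{inv}, the $k$ points $y+(n-j)\omega$, $0\le j<k$, satisfy $\log\|M_{m'}\|<(L-\sigma/2)m'$. So they lie in the at most $Cm'$ arcs given by Theorem \ref{ldt} for $\sigma/2$ and $m'$.

Take $\eps<c\delta$. Since $q'\le Ne^{\eps N}$, each arc is shorter than $1/(2q')$. It is therefore visited at most twice at times in $[-N,N)$. It follows that a $k$-separated subset of our set has at most $2Cm'/k\le K(\sigma)$ elements. Take a maximal such subset, and note that $2k\le m$.
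\end{proof}

\section{Using Lagrange interpolation}

By Corollary \ref{count}, an eigenvector is concentrated on a few short pieces of the orbit. A polynomial of low degree can therefore tell two eigenvectors apart.

\begin{lemma}\label{sep}
For $\gamma,c\in(0,1)$ there is $\eps=\eps(\gamma,c)>0$ such that the following holds for all large $\eps$-regular $N$, all $y$, and all disjoint intervals $I_1,I_2\subset[0,N)$. The set of $t$ for which there exist
\begin{equation}\label{double}
E_i\in\spec H_{I_i}(y)\quad\text{with}\quad L(E_i)\ge\gamma\quad(i=1,2),\qquad|E_1-E_2|\le e^{-cN}
\end{equation}
has probability at most $e^{-cN/3}$.
\end{lemma}

\begin{proof}
Let $K=K(\gamma/4)$ and $K'=2K+5$. Choose $\delta<\frac14$ with $\xi(4K+8)\delta<c/8$, and put $m=\lceil\delta N\rceil$. Take $\eps$ so small that Corollary \ref{count} applies and
\[
7K'\eps<\min(\gamma\delta/2,\,c/8).
\]

Assume \eqref{double}, and let $\phi_1,\phi_2$ be the normalized eigenvectors. Suppose that $[n-m,n+m]\subset I_i$ and
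\[
\log\|M_{[n-m,n+m)}(y,E_i)\|\ge2m(L(E_i)-\gamma/4).
\]
Since $|\Phi_i(n\pm m)|\le C$, the first inequality in \eqref{three} and Lemma \ref{upper} give
\[
|\phi_i(n)|\le e^{(L(E_i)+o(1))m-2m(L(E_i)-\gamma/4)}\le e^{-\gamma m/3}.
\]
Put $p_n=\phi_1(n)^2$ on $I_1$, $p_n=-\phi_2(n)^2$ on $I_2$, and $p_n=0$ elsewhere. By Corollary \ref{count} at length $2m$, one has $|p_n|\le e^{-2\gamma m/3}$ outside a set $\cS\subset[0,N)$ which is a union of at most $2K+4$ intervals of length at most $2m$.

Pick $n_0$ with $p_{n_0}\ge1/N$. Then $n_0\in\cS$. Define
\[
W(z)=\prod_{n\in\cS\setminus\{n_0\}}\big(z-e(y+n\omega)\big).
\]
The index set is a disjoint union of at most $K'$ intervals. On it one has $|e(n\omega)-e(n_0\omega)|\ge1/q'\ge e^{-\eps N}/N$. So Lemma \ref{sines} gives
\[
\max_{|z|=1}|W(z)|\le e^{K'\eps N},\qquad|W(e(y+n_0\omega))|\ge e^{-5K'\eps N}.
\]
Consequently
\[
\Big|\sum_np_nW(e(y+n\omega))\Big|\ge\frac{e^{-5K'\eps N}}N-Ne^{K'\eps N-2\gamma m/3}\ge\frac{e^{-5K'\eps N}}{2N}.
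\]
The coefficients of $W$ are bounded by $e^{K'\eps N}$, and $\sum p_n=0$. Hence for some $k$ with $1\le k\le|\cS|\le(4K+8)m$,
\[
\Big|\sum_np_n\,e(k(y+n\omega))\Big|\ge2e^{-7K'\eps N}.
\]
By first order perturbation theory, the real and imaginary parts of this sum, multiplied by $\rho e^{-\xi k}$, are the derivatives of $E_1-E_2$ in $t_k$ and $t_{-k}$. By the choice of $\delta$ and $\eps$, there is thus an index $\nu$, with $0<|\nu|\le N$, such that
\begin{equation}\label{trans}
|E_1-E_2|\le e^{-cN},\qquad|\partial_{t_\nu}(E_1-E_2)|\ge e^{-cN/2}.
\end{equation}

Fix $\nu$, the labels of the two eigenvalues, and all coordinates of $t$ except $t_\nu$. If $E_1-E_2=v$, then
\[
\det(H_{I_1}\otimes1-1\otimes H_{I_2}-v)=0 .
\]
This is a polynomial in $t_\nu$ of degree at most $N^2$. It vanishes identically for at most finitely many $v$. So $E_1-E_2$ takes almost every value at most $N^2$ times. By change of variables, \eqref{trans} holds on a set of $t_\nu$ of measure at most $2N^2e^{-cN/2}$. It remains to sum over the at most $2N^3$ choices of $\nu$ and of the labels.
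\end{proof}

Let $Y_N(\gamma,c)$ be the set of $y$ for which \eqref{double} holds for some pair $I_1,I_2$. The condition \eqref{double} is closed in $(t,y)$. By Fubini's theorem and Markov's inequality,
\[
\PP\{\mes Y_N(\gamma,c)>e^{-cN/4}\}\le N^4e^{-cN/12}
\]
for large $\eps(\gamma,c)$-regular $N$. By the Borel--Cantelli lemma, almost every $t$ has the following property: for all rational $\gamma,c\in(0,1)$,
\begin{equation}\label{good}
\mes Y_N(\gamma,c)\le e^{-cN/4}\qquad\text{for all large $\eps(\gamma,c)$-regular }N .
\end{equation}
We fix such a $t$ for the rest of the paper. Randomness is not used again.

Let $\cJ\subset(-E_*,E_*)$ be a compact interval with rational endpoints on which $L>0$. Fix a rational $\gamma=\gamma(\cJ)$ with $0<\gamma<\min(1,\min_\cJ L)$. For rational $c\in(0,\gamma/10)$ we define two sets of energies.
\begin{enumerate}
\item[(i)] $Z_N(\cJ,c)$ consists of those $E\in\cJ$ for which there are $y$ and disjoint intervals $I_1,I_2\subset[0,N)$ with
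\[
\dist(E,\spec H_{I_i}(y))\le e^{-2cN},\qquad i=1,2 .
\]
\item[(ii)] For a denominator $q$ put $\ell=\lfloor q/2\rfloor$ and $F=M_{[-\ell,\ell)}$. Then $Z'_q(\cJ,c)$ consists of those $E\in\cJ$ for which, at some point $(y,E)$,
\[
\|F\|\le e^{cq},\qquad\|\partial_EF\|\ge e^{(L-c)q},\qquad\|\partial_yF\|\le e^{(L-3c)q}.
\]
\end{enumerate}

\begin{lemma}\label{cover}
For large $\eps(\gamma,c)$-regular $N$, the set $Z_N(\cJ,c)$ can be covered by $N^C$ intervals of length $e^{-cN/5}$. For large $q$, the set $Z'_q(\cJ,c)$ can be covered by $q^C$ intervals of length $e^{-cq/5}$.
\end{lemma}

\begin{proof}
Truncate the Fourier series of $a_t$ and $b$ at degree $N^2$. The resulting operator $\tilde H$ differs from $H$ by less than $e^{-2cN}$, and its off-diagonal entries do not vanish. For each pair $I_1,I_2$ consider the set of $(y,E,E_1,E_2)$ with
\[
E\in\cJ,\qquad\det(\tilde H_{I_i}(y)-E_i)=0,\qquad|E-E_i|\le2e^{-2cN}\quad(i=1,2).
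\]
The $E$-projections of these sets cover $Z_N$. By (C), in the variables $\cos2\pi y$, $\sin2\pi y$, $E$, $E_1$, $E_2$, each set has at most $N^C$ components. The $y$-projection of a component is an arc contained in $Y_N(\gamma,c)$. By \eqref{good} its length is at most $e^{-cN/4}$. The eigenvalues of $\tilde H_{I_1}(y)$ are simple, so on a component $E_1$ is a single eigenvalue branch. This branch is Lipschitz in $y$ with a constant independent of $N$. Hence $E$ varies by at most $Ce^{-cN/4}$ on the component. This proves the first claim.

Let $(y,E)$ be as in (ii), and let $L=L(E)$. Take an entry of $F$ whose $E$-derivative has modulus at least $\frac12e^{(L-c)q}$. Let $u$ be its Fourier truncation in $y$ at degree $q^2$. The error is less than $1$ in $C^2$. By Lemma \ref{upper} and (A), the first derivatives of $u$ at $(y,E')$ vary by at most $e^{(L/2+o(1))q}$ on the interval $|E'-E|\le e^{-Lq/2}$. Since $c<L/10$, this interval contains a point $E'$ such that $(y,E')$ lies on
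\[
\mathcal C=\{u=0,\ |u_y|<e^{-cq}|u_E|\}\subset\T\times\R .
\]
By (C), $\mathcal C$ has at most $q^C$ components. It is locally a graph over $y$ with slope less than $e^{-cq}$. It has at most $q$ points over each $y$, because $u$ has degree at most $q$ in $E$. So the energy varies by at most $qe^{-cq}$ on each component. There are four choices of the entry, and $|E-E'|\le e^{-\gamma q/2}$. The second claim follows.
\end{proof}

Choose $\eps'=\eps'(\cJ,c)\le\eps(\gamma,c)$ so small that Theorem \ref{ldt} applies with $\sigma=\gamma/4$ and $\delta=c/(20\log C_0)$. Define
\[
\cE=\bigcup_{\cJ,c}\Big(\limsup_{N\ \eps'\text{-regular}}Z_N(\cJ,c)\ \cup\ \limsup_{k\to\infty}Z'_{q_k}(\cJ,c)\Big).
\]

\begin{lemma}\label{dim}
The set $\cE$ has Hausdorff dimension zero and satisfies part {\rm(1)} of Theorem \ref{main}.
\end{lemma}

\begin{proof}
The union is countable, so we may fix $\cJ$ and $c$. The first claim follows from Lemma \ref{cover}, since $\sum_NN^Ce^{-scN/5}<\infty$ for every $s>0$.

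For the second claim write $N=q$ in case (ii). In each covering interval at scale $N$ that meets $\cJ$, choose a point $E_i\in\cJ$. Put $m=\lceil\delta N\rceil$, with $\delta$ as above. Suppose that \eqref{eq} has a nonzero polynomially bounded solution. By \eqref{three} with $v=\Phi(0)$, and by Lemma \ref{upper},
\[
\|M_{[-m,m)}(x,E)\|\le e^{(L(E)+o(1))m}.
\]
If $|E-E_i|\le e^{-cN/5}$, then by \eqref{lip} the matrix changes by at most $1$ when $E$ is replaced by $E_i$. So for large $N$,
\[
\log\|M_{2m}(x-m\omega,E_i)\|<2m(L(E_i)-\gamma/4).
\]
By Theorem \ref{ldt}, the point $x$ then lies in one of $N^C$ arcs of length at most $e^{-c'N}$. These arcs do not depend on $x$ or $E$. If $E$ belongs to one of the two upper limits, this happens for infinitely many $N$. Such $x$ form a set of dimension zero.
\end{proof}

\section{Using the avalanche principle}

The avalanche principle of \cite{GS} recovers the norm of a long product from the norms of its blocks and of their adjacent pairs. We need versions in which a pair may lose an exponentially large factor, and we prove them directly. The first one shows that a loss of growth produces a nearby eigenvalue.

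\begin{lemma}\label{loss}
For $0<\eta<1$ there are $c,\eps>0$ such that the following holds for all large $\eps$-regular $N$, all $y$, all $|E|\le E_*$ and all intervals $I\subset[0,N)$:
\[
\log\|M_I(y,E)\|\le L|I|-\eta N\quad\Longrightarrow\quad\dist(E,\spec H_I(y))\le e^{-cN}.
\]
\end{lemma}

\begin{proof}
Let $K=K(\eta/4)$, $\delta=\eta/(8(K+1)\log C_0)$ and $m=\lceil\delta N\rceil$. Write $M_I=P_p\cdots P_1$, where all blocks have length $m$, except that the last may be shorter. By Corollary \ref{count}, all but $K+1$ of them have length $m$ and satisfy $\log\|P_i\|\ge(L-\eta/4)m$. The others have norm at least one. So $\sum\log\|P_i\|\ge L|I|-\eta N/2$, and
\[
\sum_{i=1}^{p-1}\log\frac{\|P_{i+1}\|\,\|P_i\cdots P_1\|}{\|P_{i+1}\cdots P_1\|}=\sum_{i=1}^p\log\|P_i\|-\log\|M_I\|\ge\frac{\eta N}2 .
\]
Since $p-1\le1/\delta$, there are adjacent subintervals $[s,n)$ and $[n,s')$ of $I$ such that $P=M_{[s,n)}$ and $Q=M_{[n,s')}$ satisfy
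\[
\|QP\|\le e^{-\Delta}\|Q\|\|P\|,\qquad\Delta=\delta\eta N/2 .
\]
As $\|QP\|\ge\max(\|P\|/\|Q\|,\|Q\|/\|P\|)$, both $\|P\|$ and $\|Q\|$ are at least $e^{\Delta/2}$.

Let $v_-$ and $v_+$ be unit vectors most contracted by $P^{-1}$ and $Q$, respectively. Then $\|QP\|\ge\|Q\|\|P\||\det(v_-,v_+)|$. After a change of sign, $|v_--v_+|\le2e^{-\Delta}$. Let $\phi_\pm$ be the solutions with $\Phi_\pm(n)=v_\pm$. Define $\psi=\phi_-$ on $[s,n)$, $\psi=\phi_+$ on $[n,s')$, and $\psi=0$ elsewhere. Then $\|\psi\|\ge1/C$, and
\[
\|(H_I(y)-E)\psi\|\le C\big(|\Phi_-(s)|+|v_--v_+|+|\Phi_+(s')|\big)\le Ce^{-\Delta/2}.
\]
The claim follows with $c=\delta\eta/5$.
\end{proof}

For the rest of the paper fix $\Gamma$ and a point $E\notin\cE$ of the spectrum with $L=L(E)>0$. Fix also an interval $\cJ\ni E$ as in Section 3. Tame means $\Gamma$-tame. All thresholds and error terms below are uniform in $x$ and in the solution.

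\begin{lemma}\label{regular}
For any $\eta>0$ there is $\eps>0$ such that, if $N$ is large and $\eps$-regular and \eqref{eq} has a solution which is tame on $[-N,N]$, then
\[
\log\|M_{\pm N}(x,E)\|\ge(L-\eta)N .
\]
Moreover, for $0\le n\le N$ this solution satisfies
\begin{equation}\label{decay}
|\Phi(\pm n)|\le e^{\eta N+o(N)}\big(e^{-Ln}+e^{-L(N-n)}\big)|\Phi(0)| .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\eta<\min(1,L)$. Put $m=\lfloor\eta N/(8L)\rfloor$, $I_1=[-m,m)$ and $I_2=[m,N-m)$. By tameness, \eqref{three} and Lemma \ref{upper},
\[
\log\|M_{I_1}\|\le Lm+o(N)\le L|I_1|-\eta N/10 .
\]
Suppose that $\log\|M_N\|<(L-\eta)N$. Since $M_{I_2}=M_{[N-m,N)}^{-1}M_NM_m^{-1}$, also
\[
\log\|M_{I_2}\|\le(L-\eta)N+2Lm+o(N)\le L|I_2|-\eta N/10 .
\]
The union $I_1\cup I_2$ consists of $N$ consecutive integers. Apply Lemma \ref{loss} to both intervals, with $y=x-m\omega$. It gives $E\in Z_N(\cJ,c)$ for a rational $c<\gamma/10$ that depends only on $\eta$ and $\cJ$. If $\eps\le\eps'(\cJ,c)$, this is possible for only finitely many $N$, because $E\notin\cE$. For $M_{-N}$ use $I_2=[-N+m,-m)$.

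Finally, \eqref{decay} follows from \eqref{three} with $v=\Phi(\pm n)$, from Lemma \ref{upper} and from tameness.
\end{proof}

For a denominator $q$ we write $X\lesssim Y$ if $X\le e^{o(q)}Y$ as $q\to\infty$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. As before, $\ell=\lfloor q/2\rfloor$ and $F=M_{[-\ell,\ell)}$.

\begin{lemma}\label{slope}
If \eqref{eq} has a solution which is tame on $[-q,q]$, then
\[
\|M_{\pm q}(x)\|\approx e^{Lq},\qquad\|F(x)\|\approx1,\qquad\|\partial_xF(x)\|\approx e^{Lq}.
\]
\end{lemma}

\begin{proof}
The number $N=q$ is $\eps$-regular for every $\eps$. So Lemmas \ref{regular} and \ref{upper} give the first claim, together with $|\Phi(\pm\ell)|\lesssim e^{-Lq/2}|\Phi(0)|$. Now \eqref{three} with $v=\Phi(0)$ gives $\|F\|\lesssim1$. By \eqref{green},
\[
|\Phi(\ell)|\,\|\partial_EF\|\,|\Phi(-\ell)|\ge\phi(0)^2+\phi(-1)^2\ge|\Phi(0)|^2/C ,
\]
so $\|\partial_EF\|\gtrsim e^{Lq}$. For every small rational $c>0$ and all large $q$ we have $E\notin Z'_q(\cJ,c)$. Hence $\|\partial_xF\|>e^{(L-3c)q}$. The matching upper bound is Lemma \ref{upper}.
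\end{proof}

We turn to the scales that are not regular. There the blocks of length $q$ have norm about $e^{Lq}$, while the $j$-th adjacent pair loses a factor of about $q'/j$. The gain exceeds the loss at every such scale when $L>\beta$.

\begin{prop}\label{chain}
Assume $L>\beta$. There is $C_*\ge2$ such that the following holds for each fixed $\eps>0$. Let $q<q'$ be large consecutive denominators, and suppose that
\[
q<2n,\qquad 2ne^{\eps q}<q' .
\]
Let $\phi$ be tame on $[-C_*n,C_*n]$. Put $j_*=\lfloor n/q\rfloor+1$ and $\Lambda_j=je^{Lq}/q'$.
\begin{enumerate}
\item[{\rm(1)}] For every solution $\psi$, and for $0\le j\le j_*$ and $0\le k\le q$,
\[
|\Psi(jq+k)|\approx e^{-Lk}|\Psi(jq)|+e^{-L(q-k)}|\Psi((j+1)q)| .
\]
\item[{\rm(2)}] For $1\le j\le j_*$ one has $|\Phi(jq)|\approx\Lambda_j^{-1}|\Phi((j-1)q)|$.
\item[{\rm(3)}] If $\Psi(0)$ is a unit vector orthogonal to $\Phi(0)$, then $|\Psi(q)|\approx e^{Lq}$, and $|\Psi((j+1)q)|\approx\Lambda_j|\Psi(jq)|$ for $1\le j\le j_*$.
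\end{enumerate}
The same statements hold on the negative half-line.
\end{prop}

\begin{proof}
Put $\kappa=(L-\beta)/2$, and choose an integer $D$ with $\kappa(D-1)\ge1+\log C_0$. Set $J=D(j_*+1)$ and $C_*=5(D+1)$. Since $n<(j_*+1)q<5n$, we have $(J+1)q\le C_*n$. Let $h\equiv q\omega\pmod 1$, with $|h|=\|q\omega\|$. For large $q$,
\[
J|h|\le\frac{C_*n}{qq'}\le e^{-\eps q}.
\]

\emph{Single blocks.} One has $M_{[jq,(j+1)q)}(x)=M_q(x+jh)$. For $0\le j\le J$, Lemma \ref{upper} gives $\|M_q(x+jh)-M_q(x)\|\lesssim e^{(L-\eps)q}$. So by Lemma \ref{slope} each of these blocks has norm $\approx e^{Lq}$. By Lemma \ref{upper}, each of its subproducts of length $k$ then has norm $\approx e^{Lk}$. The upper bound in (1) now follows from \eqref{three} with $v=\Psi(jq+k)$. The lower bound follows by transporting this vector to the two ends of the block. So (1) holds, and indeed for all $0\le j\le J$.

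\emph{Adjacent pairs.} By Taylor's formula and Lemma \ref{upper},
\[
\|F(x+jh)-F(x)-jh\,\partial_xF(x)\|\lesssim(jh)^2e^{Lq}\lesssim e^{-\eps q}\Lambda_j .
\]
By Lemma \ref{slope}, $\|F(x)\|\approx1$ and $\|jh\,\partial_xF(x)\|\approx\Lambda_j$. Also $\Lambda_j\gtrsim e^{2\kappa q}$ for $j\ge1$. Therefore
\[
\|M_{[jq-\ell,jq+\ell)}(x)\|=\|F(x+jh)\|\approx\Lambda_j,\qquad1\le j\le J .
\]
For any nonzero solution $\psi$ put $r_j=|\Psi(jq)|$. Apply \eqref{three} with $v=\Psi(jq)$, $P=M_{[jq-\ell,jq)}$ and $Q=M_{[jq,jq+\ell)}$. Here $\alpha_0\approx\Lambda_jr_j$, and $\alpha_\pm\approx r_j+r_{j\pm1}$ by (1). Since $\Lambda_j$ is exponentially large, the terms $r_j$ can be absorbed. We obtain
\begin{equation}\label{rec}
\Lambda_jr_j\lesssim\max(r_{j-1},r_{j+1}),\qquad r_{j\mp1}\lesssim\Lambda_jr_j+r_{j\pm1},\qquad1\le j\le J .
\end{equation}
In particular, for large $q$,
\begin{equation}\label{convex}
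e^{\kappa q}r_j\le\max(r_{j-1},r_{j+1}).
\end{equation}

\emph{The tame solution.} Take $\psi=\phi$, and suppose that $r_{j+1}\ge r_j$ for some $0\le j\le j_*$. By \eqref{convex} and induction, $r_{i+1}\ge e^{\kappa q}r_i$ for $j<i\le J$. Since $r_{j+1}\ge C_0^{-(j_*+1)q}r_0$, this yields
\[
r_{J+1}\ge e^{\kappa q(D-1)(j_*+1)}C_0^{-(j_*+1)q}r_0\ge e^nr_0 .
\]
This contradicts tameness. So $r_{j+1}<r_j$ for $0\le j\le j_*$. Now \eqref{rec} gives $r_{j-1}\approx\Lambda_jr_j$ for $1\le j\le j_*$, which is (2).

\emph{The growing solution.} Let $\psi$ be as in (3). Since $\|M_q\|\approx e^{Lq}$ and $|\Phi(q)|<|\Phi(0)|$, we have $r_1\approx e^{Lq}$, and so $r_1>r_0$. By \eqref{convex} the sequence $r_j$ increases. Then \eqref{rec} gives $r_{j+1}\approx\Lambda_jr_j$.

On the negative half-line use the blocks $M_{-q}(x-jh)$ and the pairs $F(x-jh)$. The argument is the same, since \eqref{three} is symmetric in $\alpha_+$ and $\alpha_-$.
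\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Lemma \ref{dim}.

\emph{Part {\rm(2)}.} It suffices to prove \eqref{asym} with an absolute multiple of $\eta$ in place of $\eta$. We treat $+n$; the case $-n$ is the same. Normalize $|\Phi(0)|=1$, and take $\eps\le\eta$ from Lemma \ref{regular}. Let $N=2n$, $q<N\le q'$ and $j=\lfloor n/q\rfloor$. Note that $q\to\infty$ as $n\to\infty$.

Suppose first that $N$ is $\eps$-regular. By \eqref{decay} and Lemma \ref{upper},
\[
e^{-(L+\eta)n}\le\|M_n\|^{-1}\le|\Phi(n)|\le e^{-(L-3\eta)n}.
\]
For $0\le i\le j+1$ we have $i\le q'$ and $iq<3n$. Hence
\[
1\le\frac{(q')^i}{i!}\le(qe^{\eps q})^i\,\frac{(N/q)^i}{i!}\le(qe^{\eps q})^ie^{N/q}\le e^{4\eta n}.
\]
Inserting this in the definitions of $f$ and $g$, we find
\[
e^{-Ln}\le f(n)\le2e^{-(L-4\eta)n},\qquad e^{(L-4\eta)n}\le g(n)\le2e^{Ln}.
\]
This proves \eqref{asym} in the regular case.

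Suppose now that $2ne^{\eps q}<q'$. For large $q$ we have $q'/\Gamma\ge C_*n$, and so $S\ge C_*n$. Thus Proposition \ref{chain} applies. Note that $R_i=(\Lambda_1\cdots\Lambda_i)^{-1}$, and that a product of at most $j+2$ factors $e^{o(q)}$ is $e^{o(n)}$. So parts (2) and (3) of the proposition give
\[
|\Phi(iq)|=e^{o(n)}R_i,\qquad|\Psi(iq)|=e^{o(n)}G_i,\qquad i=j,\,j+1 .
\]
Part (1) of the proposition then gives $|\Phi(n)|=e^{o(n)}f(n)$ and $|\Psi(n)|=e^{o(n)}g(n)$. Finally,
\[
|\Psi(n)|\le\|M_n\|\le|\Psi(n)|+|\Phi(n)|,
\]
while $f(n)\le2$ and $g(n)\ge1$, because $R_j,R_{j+1}\le1$. Hence $\|M_n\|=e^{o(n)}g(n)$.

\emph{Part {\rm(3)}.} We may assume $\eps<L$. Put $\Gamma=2$ and $\delta=\eps/(4\log C_0)$. We first make one step of the hierarchy. Let $n=jq$ and $\phi$ satisfy the assumptions of Proposition \ref{chain}, and put
\[
v=\frac{\Phi(0)}{|\Phi(0)|},\qquad v'=\frac{\Phi(n)}{|\Phi(n)|}.
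\]
By parts (1) and (2) of the proposition, both $|M_\ell(x)v|$ and $|M_\ell(x+jh)v'|$ are $\lesssim e^{-Lq/2}$. Moreover,
\[
\|M_\ell(x)\|\approx e^{Lq/2},\qquad\|M_\ell(x+jh)-M_\ell(x)\|\lesssim e^{(L/2-\eps)q}.
\]
Every $2\times2$ matrix $M$ satisfies $|\det(v,v')|\,\|M\|\le|Mv|+|Mv'|$. So $|v\mp v'|\lesssim e^{-\eps q}$ for one choice of the sign. For $|s|\le\delta q$, \eqref{lip} now gives
\[
|M_s(x)v\mp M_s(x+jh)v'|\lesssim C_0^{\delta q}e^{-\eps q}.
\]
Both vectors have norm at least $C_0^{-\delta q}$, and $C_0^{2\delta}=e^{\eps/2}$. Therefore, for large $q$,
\begin{equation}\label{copy}
\left|\log\frac{|\Phi(n+s)|}{|\Phi(n)|}-\log\frac{|\Phi(s)|}{|\Phi(0)|}\right|\le e^{-\eps q/3},\qquad|s|\le\delta q .
\end{equation}
The same holds with $-n$ in place of $n$.

Choose $k_*$ so large that \eqref{copy} is available for $q\ge q_{k_*}$, that $C_*e^{-\eps q_{k_*}}\le\delta$, and that
\[
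\sum_{k'\ge k}e^{-\eps q_{k'}/3}\le e^{-\delta q_k}\le\log2\qquad\text{for all }k\ge k_* .
\]
Put $m_i=m_{i-1}+j_iq_{k_i}$. We apply \eqref{copy} successively, with the origin moved to $m_0,m_1,\dots,m_{p-1}$. At $m_0$ the solution is tame on all of $\Z$. After $i$ steps, adding the estimates \eqref{copy} gives $|\Phi(m_i+s)|\le2|\Phi(m_i)|$ for $|s|\le\delta q_{k_i}$. This is the tameness needed for the next step, because
\[
C_*|j_{i+1}|q_{k_{i+1}}\le C_*e^{-\eps q_{k_{i+1}}}q_{k_{i+1}+1}\le\delta q_{k_i}.
\]
Adding all $p$ estimates for $|s|\le\delta q_{k_p}$ proves part (3).
\end{proof}

\end{document}
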